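\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\bh}{\mathbb{H}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\be}{\mathbb{E}}
\newcommand{\modm}{\mathcal{M}}
\newcommand{\mbar}{\overline{\mathcal{M}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[Siegel volume and random Jacobians]{The Siegel volume of the moduli space of curves and the geometry of a random Jacobian.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32G15; 14H40; 14H42; 60D05}

\begin{abstract}
\noindent We find the large genus asymptotics of the degree of the Jacobian locus, and describe a curve chosen at random with respect to the Siegel volume. The method is to express the density of the Siegel volume relative to the Weil-Petersson volume, asymptotically, as a product over closed geodesics. It follows that the two measures are contiguous, that the length spectrum tends to a Poisson process governed by the Eisenstein series $E_2$, and that the shortest period of a random Jacobian has an explicit limit law.
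\end{abstract}

\maketitle

\section{Introduction}
Let $\modm_g$ be the moduli space of genus $g$ curves, of dimension $N=3g-3$. The period map pulls the invariant K\"ahler form of Siegel space back to a semipositive form $\omega_\lambda$ on $\modm_g$ representing the Hodge class $\lambda$. The total mass of $\omega_\lambda^N$ is the intersection number $\int_{\mbar_g}\lambda^N$, the {\em degree of the Jacobian locus}. Dividing by it gives the {\em Siegel probability measure} $\bp_S$, which is the notion of random Jacobian inherited from the moduli space of abelian varieties. This paper answers two questions as $g\to\infty$: how large is the Jacobian locus, and what does a typical point of it look like?

Faber \cite{Fab} computed the degree in low genus, and Grushevsky \cite{Gru} bounded it from above using Weil-Petersson volumes, with a view to the Schottky problem. (The large genus behaviour of slopes of effective divisors, a different question about $\lambda$, is treated in \cite{BGr}.) Buser and Sarnak \cite{BSa} showed that the squared length $m(JX)$ of the shortest period of a Jacobian is $O(\log g)$, that this order is attained, and that other principally polarised abelian varieties reach order $g$. To our knowledge neither the asymptotics of the degree nor any limit law for $\bp_S$ was known. Put
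\[ c=\int_0^{2\pi}\frac{1-\cos\theta}{\theta}\,d\theta=2.43765\ldots \]
and let $\kappa=\kappa_1$ be the first Mumford class.

\begin{theorem}\label{th:degree}
As $g\to\infty$,
\[ \int_{\mbar_g}\lambda^{N}\sim\frac{e^{c}}{12^{N}}\int_{\mbar_g}\kappa^{N}
\sim C_{MZ}\,e^c\,\frac{(3g-3)!\,(2g-3)!\,(4\pi^2)^{2g-3}}{(24\pi^2)^{3g-3}\sqrt g} \]
where $C_{MZ}$ is the Mirzakhani-Zograf constant.
\end{theorem}

A great deal is known about the Weil-Petersson probability measure $\bp_{WP}$. In particular, Mirzakhani and Petri \cite{MPe} proved that the lengths $\ell_\gamma$ of the primitive unoriented closed geodesics $\gamma$ on a $\bp_{WP}$-random hyperbolic surface converge to a Poisson process of intensity
\[ d\nu=\frac{\cosh\ell-1}{\ell}\,d\ell=d\,\Phi(\ell^2),\qquad \Phi(x)=\sum_{j\geq1}\frac{x^j}{2j\,(2j)!}. \]
Such results depend on Mirzakhani's integration formula, and hence on the fact that Fenchel-Nielsen coordinates are Darboux coordinates. This is not available for $\omega_\lambda$. We transfer them by computing the density
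\[ D=(12\,\omega_\lambda)^N/\omega_\kappa^N \]
where $\omega_\kappa$ is the multiple of the Weil-Petersson form that represents $\kappa$. Write $E_2(q)=1-24\sum_{m\geq 1}q^m/(1-q^m)^2$ and define
\[ u(\ell)=\ell^2E_2(e^{-\ell}),\qquad \phi(\ell)=\frac{d\,\Phi(u(\ell))}{d\,\Phi(\ell^2)}. \]

\begin{theorem}\label{th:density}
There is $a>0$ such that, with $\bp_{WP}$-probability tending to $1$,
\[ \Big|D(X)-e^6\prod_\gamma\phi(\ell_\gamma)\Big|\leq g^{-a}. \]
The product is over all primitive unoriented closed geodesics of $X$ and converges absolutely.
\end{theorem}

By itself Theorem~\ref{th:density} would allow most of the Siegel volume to sit on a set of small Weil-Petersson measure. Theorem~\ref{th:degree} excludes this, because the mean of $e^6\prod\phi$ over the Poisson process turns out to be exactly $e^c$. The two theorems together give the following.

\begin{theorem}[Contiguity]\label{th:contig}
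For measurable sets $A_g\subset\modm_g$, $\bp_S(A_g)\to0$ if and only if $\bp_{WP}(A_g)\to0$.
\end{theorem}
\noindent So every asymptotically almost sure property of Weil-Petersson random surfaces holds for Siegel random surfaces. An example is the theorem of Anantharaman and Monk \cite{AMo} that the spectral gap exceeds $\frac14-\epsilon$.

\begin{theorem}[Length spectrum]\label{th:poisson}
Under $\bp_S$ the lengths $\ell_\gamma$ converge in distribution to a Poisson process in which the mean number of points in $[0,L]$ is
\[ c+\Phi\big(L^2E_2(e^{-L})\big). \]
\end{theorem}

\begin{theorem}[Shortest period]\label{th:period}
Under both measures $m(JX)-\sys(X)/\pi\to0$ in probability. Hence for $t>0$
\[ \lim_{g\to\infty}\bp_S\big(m(JX)>t\big)=\exp\Big(-c-\Phi\big(\pi^2t^2E_2(e^{-\pi t})\big)\Big). \]
\end{theorem}

The passage from Theorems~\ref{th:degree} and \ref{th:density} to Theorems~\ref{th:contig} and \ref{th:poisson} is Le Cam's argument. A density given by a product over short cycles is familiar from the theory of random regular graphs \cite{Jan}.

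Section~\ref{sec:back} lists the results we quote and writes $D$ in terms of the Bergman kernel. Theorem~\ref{th:degree} is proven in Section~\ref{sec:imag}. The factor $\phi$ is computed in Section~\ref{sec:cyl} and Theorem~\ref{th:density} is proven in Section~\ref{sec:dens}. The remaining theorems are deduced in Section~\ref{sec:limit}, and Section~\ref{sec:example} has some numerical examples.

\section{Background}\label{sec:back}
The proofs use two ingredients, large genus Weil-Petersson geometry and the Bergman kernel. We write a.a.s.\ for ``with $\bp_{WP}$-probability tending to $1$ as $g\to\infty$''.

\subsection{Weil-Petersson volumes.}
Mirzakhani's volume polynomials \cite{MirWei} are
\[ V_{g,n}(L_1,...,L_n)=\int_{\mbar_{g,n}}\exp\Big(2\pi^2\kappa+\frac12\sum L_i^2\psi_i\Big). \]
Put $V_{g,n}=V_{g,n}(0,...,0)$ and $V_g=V_{g,0}$. We use the following facts.
\begin{itemize}
\item[(V1)] The coefficients of $V_{g,n}(L)/V_{g,n}$ are non-negative and at most those of $\prod\sinh(L_i/2)/(L_i/2)$, to which they converge as $g\to\infty$ with $n$ fixed \cite[\S3]{MirGro}, \cite[\S 3]{MPe}.
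\item[(V2)] For fixed $n$, $V_{g,n}\sim C_{MZ}(2g-3+n)!\,(4\pi^2)^{2g-3+n}/\sqrt g$, where $C_{MZ}>0$ does not depend on $n$ \cite{MZo}.
\item[(V3)] $V_{g-1,n+4}\leq V_{g,n+2}$ \cite[Lemma 3.2]{MirGro}.
\end{itemize}

\subsection{Random surfaces.}
Let $X=\Gamma\backslash\bh$. Denote by $n(L)$ the number of primitive unoriented closed geodesics of length at most $L$, and by $n^s(L)$ the number of these that are simple and non-separating. Call $X$ {\em $R$-cyclic} if for every $z\in\bh$ the elements of $\Gamma$ that move $z$ by at most $R$ lie in a cyclic subgroup. Primitive geodesics of length at most $R$ are then simple, since two of their axes cannot cross. Besides the theorem of Mirzakhani and Petri, we use the following.
\begin{itemize}
\item[(R1)] A.a.s.\ the first positive eigenvalue of the Laplacian is at least $0.002$, and no separating simple closed geodesic is shorter than $\log g$ \cite[\S4]{MirGro}.
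\item[(R2)] A.a.s.\ $X$ is $\frac14\log g$-cyclic. This is a consequence of tangle-freeness proven by Monk and Thomas \cite{MTh}.
\item[(R3)] If $L(g)\to\infty$ and $L(g)=o(\sqrt g)$, then $n^s(L(g))/n(L(g))\to1$ in probability. This is due to Wu and Xue \cite{WXu}. We only need it when $L(g)$ is a constant multiple of $\log g$.
\end{itemize}

\subsection{The Bergman kernel.}
If the hyperbolic metric is $\rho|dz|$, give $f\,dz^w$ the pointwise norm $|f|\rho^{-w}$, and take $L^p$ norms with respect to hyperbolic area. The metric also turns the restriction of a kernel to the diagonal into a function. Let $k(z,w)$ be the kernel of the orthogonal projection onto holomorphic 1-forms on $\bh$. Then
\[ k(z,z)=\frac1{4\pi},\qquad |k(z,w)|=\frac{1}{4\pi\cosh^2(d(z,w)/2)}\leq e^{-d(z,w)}. \]
The corresponding kernel for quadratic differentials is $12\pi k^2$. Write $k_\gamma$ for the pull-back of $k$ by $\gamma$ in the second variable. If $\Gamma$ is cocompact or cyclic, the absolutely convergent Poincar\'e series $12\pi\sum_{\gamma\in\Gamma}k_\gamma^2$ is the kernel of the projection onto holomorphic quadratic differentials on $\Gamma\backslash\bh$.

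Let $X$ be closed, let $e_1,...,e_g$ be an orthonormal basis of holomorphic 1-forms, and put
\[ K(z,w)=\sum_ae_a(z)\overline{e_a(w)},\qquad b(z)=K(z,z)-\frac1{4\pi}. \]
In terms of the period matrix $\tau$ and $Y={\rm Im}\,\tau$ we have $\omega_\lambda=\frac{i}{8\pi}\tr(Y^{-1}d\tau\wedge Y^{-1}d\bar\tau)$. For a harmonic Beltrami differential $\mu=\bar q/\rho^2$, Rauch's variational formula and Wolpert's formula \cite{Wol} read
\[ \omega_\lambda(\mu,\bar\mu)=\frac{i}{2\pi}\sum_{a,a'}|\langle e_ae_{a'},q\rangle|^2,\qquad
\omega_\kappa(\mu,\bar\mu)=\frac{i}{2\pi^2}\|q\|^2. \]
Thus $D(X)$ is the determinant of the operator with kernel $12\pi K^2$ on holomorphic quadratic differentials. Equivalently $D(X)=\det(1+H)$, where $H$ acts on all $L^2$ quadratic differentials with kernel
\begin{equation}\label{eq:H}
H=12\pi\Big(K^2-\sum_\gamma k_\gamma^2\Big).
\end{equation}
Since $X$ has area $4\pi(g-1)$ and $\int K(z,z)=g$, we have $\int b=1$ and
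\[ \tr H=12\pi\int_X\Big(\frac1{4\pi}+b\Big)^2-(3g-3)=6+12\pi\|b\|_2^2. \]
In terms of the regularised determinant $\det_2(1+H)=e^{-\tr H}\det(1+H)$ this gives
\begin{equation}\label{eq:D}
D(X)=e^6\exp\big(12\pi\|b\|_2^2\big)\,{\det}_2(1+H).
\end{equation}
The function $\det_2(1+\,\cdot\,)$ is defined on Hilbert-Schmidt operators, is multiplicative under direct sums, and is Lipschitz on bounded sets \cite[Chapter 9]{Sim}. The Hilbert-Schmidt norm of an operator is the $L^2$ norm of its kernel.

Finally, the integrals of $\omega_\lambda^N$ and $\omega_\kappa^N$ over $\modm_g$ are the corresponding intersection numbers on $\mbar_g$, see \cite[Theorem 5.20]{Kol} and \cite{MirWei}. Therefore
\begin{equation}\label{eq:mean}
\be_{WP}D=\int_{\mbar_g}(12\lambda)^N\Big/\int_{\mbar_g}\kappa^N.
\end{equation}

\section{Evaluation at imaginary lengths}\label{sec:imag}
Although $V_{g,n}(L)$ is defined as a volume for $L_i\geq0$, it is a polynomial and can be evaluated anywhere. Its values at $L_i=i\theta$, and especially at $2\pi i$, were studied by Do and Norbury \cite{DNo}. The Siegel volume is an integral of these values over $0\leq\theta\leq2\pi$.

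\begin{lemma}\label{th:graph}
Summing over the stable graphs $G$ of genus $g$,
\[ \frac{(24\pi^2)^N}{N!}\int_{\mbar_g}\lambda^N=\sum_G\frac1{|\Aut G|}\int_{[0,2\pi]^{E(G)}}\prod_vV_{g_v,n_v}(i\theta)\prod_e\theta_e\,d\theta_e \]
where the argument of $V_{g_v,n_v}$ at a half-edge of $e$ is $i\theta_e$.
\end{lemma}
\begin{proof}
By Mumford's relation $12\lambda=\kappa+\delta$ \cite{Mum}, the left hand side is the integral of $\exp(2\pi^2\kappa)\exp(2\pi^2\delta)$. The boundary $\delta$ has normal crossings. The branch belonging to an edge $e$ has normal class $-\Psi_e$, where $\Psi_e$ is the sum of the two $\psi$ classes at $e$. The intersection rule for boundary strata \cite[Appendix A]{GPa} therefore gives
\[ \exp(2\pi^2\delta)=\sum_G\frac1{|\Aut G|}\,\xi_{G*}\prod_e\frac{1-\exp(-2\pi^2\Psi_e)}{\Psi_e} \]
where $\xi_G$ is the gluing map. The factor at $e$ equals $\int_0^{2\pi}\exp(-\theta^2\Psi_e/2)\,\theta\,d\theta$, and $\xi_G^*\kappa$ is the sum of the classes $\kappa$ at the vertices.
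\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:degree}]
We show that the sum in Lemma~\ref{th:graph}, divided by $V_g$, tends to $e^c$. This is the first equivalence, and the second then follows from (V2). In this proof $C$ denotes absolute constants.

Put $w_m=(4\pi^2/e)^mm^{m-1}$. By Stirling's formula and (V2) for $n\leq3$, and then (V3) for $n\geq 4$,
\begin{equation}\label{eq:w}
V_{g,n}\leq Cw_{2g-2+n}\quad\text{for all }(g,n),\qquad V_g\geq w_{2g-2}/C.
\end{equation}
By (V1), a graph with $j$ edges contributes at most $B^{2j}\prod_vV_{g_v,n_v}/|\Aut G|$ in absolute value, where $B^2=\int_0^{2\pi}4\sinh^2(\theta/2)\,d\theta/\theta$.

The graph with one vertex and $j$ loops has $2^jj!$ automorphisms. By (V1) and (V2) its contribution divided by $V_g$ tends to
\[ \frac1{2^jj!}\Big(\int_0^{2\pi}\frac{4\sin^2(\theta/2)}{\theta}\,d\theta\Big)^j=\frac{c^j}{j!}, \]
and by (\ref{eq:w}) it is bounded by $CB^{2j}/j!$. So the graphs with one vertex give $e^c$ in the limit.

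Now consider graphs with $r\geq2$ vertices. Put $m=2g-2$ and $m_v=2g_v-2+n_v\geq1$, so that $\sum m_v=m$ and $n_v\leq m_v+2$. Label the vertices and the half-edges at each vertex. The number of ways to pair $2j$ half-edges is $\be|x|^{2j}$ for a standard Gaussian $x$. Hence the total contribution of these graphs, divided by $V_g$, is at most
\begin{equation}\label{eq:r}
\frac{C^r}{r!}\sum_{m_1+...+m_r=m}\frac{\prod_vw_{m_v}}{w_m}\ \be\prod_v\sum_{n\leq m_v+2}\frac{(B|x|)^n}{n!}.
\end{equation}
Let $a_v=\min(r,m/m_v)^{1/2}\geq1$. The inner sum is at most $a_v^{m_v+2}\exp(B|x|/a_v)$. Moreover
\[ a_v^{m_v+2}\leq r\,(m/m_v)^{m_v/2},\qquad\sum_v\frac1{a_v}\leq2\sqrt r,\qquad\be\,e^{2B\sqrt r|x|}\leq2e^{2B^2r}. \]
Since $\prod_vw_{m_v}/w_m=m\prod_vm_v^{-1}(m_v/m)^{m_v}$ and $r^r\leq e^rr!$, the expression (\ref{eq:r}) is at most
\[ C^r\sum_{m_1+...+m_r=m}m\prod_v\frac1{m_v}\Big(\frac{m_v}{m}\Big)^{m_v/2}
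\leq C^rr^2\Big(\sum_{1\leq i\leq m/2}(i/m)^{i/2}\Big)^{r-1}. \]
For the last inequality, single out a largest $m_v$. It is at least $m/r$, and the others are at most $m/2$. The sum over $i$ is at most $\sum_i(i/m)^{1/2}2^{-(i-1)/2}=O(m^{-1/2})$. Summing over $r\geq2$ gives $O(g^{-1/2})$.
\end{proof}

\section{The cylinder}\label{sec:cyl}
Let $Z_\ell$ be the hyperbolic cylinder with core geodesic of length $\ell$. Its group is cyclic, so $K=\sum_\gamma k_\gamma$ converges absolutely. Define $b_\ell=\sum_{\gamma\neq1}k_\gamma(z,z)$, and define $H_\ell$ by (\ref{eq:H}).

\begin{lemma}\label{th:cyl}
The function $u$ increases from $-4\pi^2$ to $\infty$, the function $\phi$ is positive, and
\[ \exp\big(12\pi\|b_\ell\|_2^2\big)\,{\det}_2(1+H_\ell)=\det(1+H_\ell)=\phi(\ell). \]
\end{lemma}
\begin{proof}
Realise $Z_\ell$ as the strip $\zeta=x+i\theta$, $|\theta|<\pi/2$, modulo $\ell\bz$, with metric $|d\zeta|/\cos\theta$. In the variable $v=\zeta-\bar\zeta'$ we have $k=p(v)/4\pi$, where $p(v)=\cosh^{-2}(v/2)$. Put
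\[ P(v)=\sum_{m\in\bz}p(v+m\ell),\qquad Q(v)=\sum_{m\in\bz}p(v+m\ell)^2. \]
The projection onto holomorphic quadratic differentials has kernel $3Q/4\pi$, and $H_\ell$ has kernel $3(P^2-Q)/4\pi$. The differentials $e^{2\pi im\zeta/\ell}d\zeta^2$ form an orthogonal basis of the image of the projection. So $H_\ell$ vanishes on their orthogonal complement, and $1+H_\ell$ acts on the $m$th of them by the ratio $t_m$ of the $m$th Fourier coefficients of $P^2$ and $Q$.

Since $p''=p-\frac32p^2$, we have $Q=\frac23(P-P'')$. The function $P$ is elliptic with periods $\ell$ and $2\pi i$, and has a single pole modulo periods. Writing
\begin{equation}\label{eq:E2}
E_2=E_2(e^{-\ell})=1-6\sum_{m\geq1}\sinh^{-2}(m\ell/2),
\end{equation}
the expansion at the pole is $P(\pi i+t)=-4t^{-2}+\frac13E_2+O(t^2)$. Both $P^2$ and $\frac23(E_2P-P'')$ therefore have principal part $16t^{-4}-\frac83E_2t^{-2}$, so they differ by a constant. It follows that
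\[ t_m=\frac{4\pi^2m^2+u(\ell)}{4\pi^2m^2+\ell^2},\qquad m\neq0. \]
For $m=0$ use $\int_\br p(v)p(v+2y)\,dv=8(y\coth y-1)/\sinh^2y$, which equals $8/3$ at $y=0$. With $y_m=m\ell/2$ this gives
\[ t_0=1+6\sum_{m\geq1}\frac{y_m\coth y_m-1}{\sinh^2y_m}=E_2+\frac\ell2\frac{dE_2}{d\ell}=\frac{u'(\ell)}{2\ell}. \]
In particular $u'>0$. By (\ref{eq:E2}), $u(\ell)\to-24\sum m^{-2}=-4\pi^2$ as $\ell\to0$, so all the $t_m$ are positive. Since
\[ \Phi'(x)=\frac{\sinh^2(\sqrt x/2)}{x}=\frac14\prod_{m\geq1}\Big(1+\frac{x}{4\pi^2m^2}\Big)^2, \]
the operator $H_\ell$ is of trace class and $\det(1+H_\ell)=\prod_mt_m=\phi(\ell)$.

It remains to show that $\tr H_\ell=12\pi\|b_\ell\|_2^2$. On the diagonal the kernel of $H_\ell$ is
\[ 12\pi b_\ell^2+6\sum_{\gamma\neq1}k_\gamma-12\pi\sum_{\gamma\neq1}k_\gamma^2 \]
and both sums converge in $L^1$. For $w=1,2$ the integral of $k_\gamma^w$ over the diagonal is a multiple of
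\[ \int_{-\pi/2}^{\pi/2}\cos^{2w-2}\theta\ \cosh^{-2w}(i\theta+m\ell/2)\,d\theta,\qquad m\neq0. \]
The second factor is a power series in $e^{2i\theta}$ or $e^{-2i\theta}$ that starts in degree $w$. The first is a Laurent polynomial of degree $w-1$. So the integral vanishes.
\end{proof}

\noindent {\em Remark.} The appearance of $E_2$ agrees with the theorem of Zograf and Takhtajan \cite{ZTa} that a multiple of $\log Z'(1)$ is a potential for $12\omega_\lambda-\omega_\kappa$, where $Z$ is the Selberg zeta function. The Euler factor of a geodesic at $1$ is $\prod_m(1-e^{-m\ell})$. The Euler product diverges there, which is why we work with the Bergman kernel instead.

\section{The density}\label{sec:dens}
Fix $\eta=0.001$. Call a closed surface $X$ {\em $A$-good} if its first positive eigenvalue is at least $2\eta$, its systole is at least $1/A$, and
\begin{equation}\label{eq:count}
n(L)\leq Ae^{(1+\eta/4)L}\quad\text{for all }L>0.
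\end{equation}

\begin{lemma}\label{th:good}
$\displaystyle\lim_{A\to\infty}\liminf_{g\to\infty}\bp_{WP}(X\text{ is $A$-good})=1$.
\end{lemma}
\begin{proof}
The conditions on the eigenvalue and the systole follow from (R1) and \cite{MPe}. By Mirzakhani's integration formula \cite{MirSim}, (V1) and (V2),
\[ \be_{WP}\,n^s(L)=\frac1{2V_g}\int_0^LV_{g-1,2}(\ell,\ell)\,\ell\,d\ell=O(e^L). \]
Apply Markov's inequality at each integer $L$. With probability $1-O(1/A)$ we get $n^s(L)\leq\frac12Ae^{(1+\eta/20)L}$ for all $L$.

Let $L_j=\frac14(1+\eta/10)^j\log g$. By (R1) and (R2), a.a.s.\ $n(L)=n^s(L)$ for all $L\leq L_0$. By (R3), for each fixed $j$ we have $n(L_j)\leq2n^s(L_j)$ a.a.s. This gives (\ref{eq:count}) on $[L_{j-1},L_j]$, since $(1+\eta/20)(1+\eta/10)\leq1+\eta/4$. A bounded number of these intervals reaches $(4/\eta)\log g$. Beyond that point (\ref{eq:count}) follows, for large $A$, from the bound $n(L)=O(ge^L)$ which holds on every surface \cite[Theorem 4.1.6 and Lemma 6.6.4]{Bus}.
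\end{proof}

For the rest of this section $C$ denotes constants that depend only on $A$. On a closed surface the series $\sum k_\gamma$ is not absolutely convergent, so we sum it by shells. Choose a smooth function $\chi:\br\to[0,1]$ that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$. Put
\[ k^{\leq j}=\chi(d(z,w)-j)\,k\quad(j\geq0),\qquad k^{\leq-1}=0,\qquad k^{(j)}=k^{\leq j}-k^{\leq j-1}. \]
The kernel $k^{(j)}$ is smooth and supported where $|d(z,w)-j|\leq1$. It is $O(e^{-j})$, and so is each of its covariant derivatives.

\begin{lemma}\label{th:shell}
Let $X$ be $A$-good and $K^{(j)}=\sum_\gamma k^{(j)}_\gamma$. Then $\|K^{(j)}\|_\infty\leq Ce^{-\eta j}$ and $K=\sum_jK^{(j)}$.
\end{lemma}
\begin{proof}
The Hodge Laplacian $\Delta$ on $(1,0)$-forms on $X$ has an orthonormal eigenbasis $\varphi_i$, with eigenvalues $\beta_i$. It consists of holomorphic forms and of forms $\partial f$ with $f$ a non-constant eigenfunction. So each positive eigenvalue is $s(1-s)$ with $\frac12\leq\sigma={\rm Re}\,s\leq1-2\eta$.

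By Selberg's lemma \cite[Chapter 4]{Hej}, an invariant kernel on $\bh$ supported within bounded distance of the diagonal acts on all eigenforms of eigenvalue $\beta$ by the same scalar. For $\beta=s(1-s)>0$ we can compute this scalar on $\partial(y^s)$, whose pointwise norm is proportional to $y^\sigma$. If the kernel is $O(e^{-j})$ and supported in $d\leq j+1$, the scalar is therefore at most
\begin{equation}\label{eq:scalar}
Ce^{-j}\int_{d(i,w)\leq j+1}y^\sigma\leq C(1+j)e^{-(1-\sigma)j}\leq Ce^{-\eta j}.
\end{equation}
Let $h_j(\beta)$ be the scalar for $k^{(j)}$. Applying (\ref{eq:scalar}) to $(1+\Delta)^2k^{(j)}$ gives
\begin{equation}\label{eq:hj}
|h_j(\beta_i)|\leq Ce^{-\eta j}(1+\beta_i)^{-2}
\end{equation}
when $\beta_i>0$. Since $\Delta k=0$, (\ref{eq:scalar}) also applies to $\Delta k^{\leq j}$, and shows that $\sum_jh_j(\beta_i)=0$. For $\beta=0$ compute on the holomorphic form $k(\cdot,w)$ instead. The scalar for $k^{\leq j}$ is then $4\pi\int\chi(d-j)|k|^2=1+O(e^{-j})$. So (\ref{eq:hj}) holds in this case too, and $\sum_jh_j(0)=1$.

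The elliptic estimate $|\varphi(z)|\leq C\|(1+\Delta)\varphi\|_2$ holds because the injectivity radius is at least $1/2A$. It is equivalent to $\sum_i(1+\beta_i)^{-2}|\varphi_i(z)|^2\leq C$. Both claims now follow from $K^{(j)}(z,w)=\sum_ih_j(\beta_i)\varphi_i(z)\overline{\varphi_i(w)}$.
\end{proof}

On a good surface or a cylinder we can now write $H=12\pi\sum_{i,j}F_{ij}$ and $b=\sum_jf_j$, where
\[ F_{ij}=\sum_{\gamma\neq\gamma'}k^{(i)}_\gamma k^{(j)}_{\gamma'},\qquad f_j(z)=\sum_{\gamma\neq1}k^{(j)}_\gamma(z,z). \]
Let $H^J$ and $b^J$ be the sums restricted to $i,j\leq J$. The next lemma interpolates between an $L^\infty$ bound, which comes from the spectral gap, and an $L^1$ bound, which comes from counting geodesics.

\begin{lemma}\label{th:tail}
On an $A$-good surface
\[ \|H\|_2+\|b\|_2\leq C,\qquad\|H-H^J\|_2+\|b-b^J\|_2\leq Ce^{-\eta J/4}. \]
On a cylinder with $\ell\geq1/A$
\[ \|H_\ell\|_2+\|b_\ell\|_2\leq Ce^{-3\ell/4},\qquad\|H_\ell-H_\ell^J\|_2+\|b_\ell-b_\ell^J\|_2\leq Ce^{-3\ell/4-J/8}. \]
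\end{lemma}
\begin{proof}
For either kind of surface put
\[ I(R)=\int_{\Gamma\backslash\bh}\ \sum_{\gamma\neq1,\ d(w,\gamma w)\leq R}e^{-d(w,\gamma w)}. \]
Then $\|f_j\|_1\leq I(j+1)$. If $d(w,w')=d$, Fermi coordinates $(x,r)$ along the geodesic through $w$ and $w'$ give
\[ \int_{z\in\bh} e^{-d(z,w)-d(z,w')}\leq\int_\br\frac{dr}{\cosh r}\int_\br\frac{dx}{\cosh x\cosh(x-d)}=\frac{2\pi d}{\sinh d}. \]
Unfolding the integral over $z$ therefore gives
\[ \|F_{ij}\|_1\leq CR\,I(R),\qquad R=i+j+2. \]
A translation of length $m\ell$ moves a point at distance $r$ from its axis by $d$, where $\sinh(d/2)=\sinh(m\ell/2)\cosh r$. So on $Z_\ell$ we have $I(R)=0$ for $R<\ell$, and for all $R$
\[ I(R)\leq\sum_{m\neq0}\frac{\pi\ell}{4\sinh^2(m\ell/2)}\leq C\ell e^{-\ell}. \]
On a closed surface $I(R)$ is the sum of these cylinder terms over the primitive geodesics. By (\ref{eq:count}) it is at most $C(1+R)e^{\eta R/4}$.

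On a good surface a ball of radius $r$ contains at most $Ce^r$ points of an orbit, so $|\sum_\gamma k^{(i)}_\gamma k^{(j)}_\gamma|\leq Ce^{-(i+j)/2}$. Subtracting this sum from $K^{(i)}K^{(j)}$ and using Lemma~\ref{th:shell}, we get $\|F_{ij}\|_\infty\leq Ce^{-\eta(i+j)}$. Hence
\[ \|F_{ij}\|_2^2\leq\|F_{ij}\|_\infty\|F_{ij}\|_1\leq Ce^{-\eta(i+j)/2}. \]
On a cylinder a ball of radius $r$ contains at most $C(1+r)$ points of an orbit, so $\|F_{ij}\|_\infty\leq CR^2e^{-R}$. As $F_{ij}=0$ unless $\ell\leq R$,
\[ \|F_{ij}\|_2^2\leq Ce^{-3\ell/2-(i+j)/4}. \]
In the same way $\|f_j\|_2^2$ is at most $Ce^{-\eta j/2}$ on a good surface and at most $Ce^{-3\ell/2-j/4}$ on a cylinder. Summing the norms proves the lemma.
\end{proof}

Since $\det_2(1+H)=1+O(\|H\|_2^2)$, Lemmas~\ref{th:cyl} and \ref{th:tail} give
\begin{equation}\label{eq:phi}
\phi(\ell)=1+O(e^{-3\ell/2}),\qquad\ell\to\infty.
\end{equation}
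In particular $\prod_\gamma\phi(\ell_\gamma)$ converges absolutely on every closed surface.

\begin{proof}[Proof of Theorem~\ref{th:density}]
Let $J=\lfloor\frac18\log g\rfloor-1$ and $R=2J+2$. Suppose that $X$ is $A$-good and $R$-cyclic. For a maximal cyclic subgroup $\Gamma_0\subset\Gamma$ let $U(\Gamma_0)\subset\bh$ be the set of points moved at most $R$ by some non-trivial element of $\Gamma_0$. These sets are disjoint and permuted by $\Gamma$, and the stabiliser of $U(\Gamma_0)$ is $\Gamma_0$. So the quotients $\Gamma_0\backslash U(\Gamma_0)$ embed in $X$ as disjoint collars, one for each primitive geodesic of length at most $R$.

Suppose that the sum defining $H^J$ has a non-zero term at $(z,w)$. Choose the lift $w$ so that this term is indexed by the pair $1,\gamma$. Then $d(z,w)\leq J+1$ and $d(z,\gamma w)\leq J+1$, so $\gamma$ moves both $z$ and $w$ by at most $R$. Thus $z$ and $w$ lie in the same set $U(\Gamma_0)$. Every $\gamma'$ with $d(z,\gamma'w)\leq J+1$ moves $w$ by at most $R$, and so lies in $\Gamma_0$. This shows that the kernel $H^J$ is supported on pairs of points in a common collar. There it agrees with the kernel of the corresponding cylinder, which by the same argument is supported in that collar. The same holds for $b^J$. Up to a zero summand, therefore,
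\[ H^J\cong\bigoplus_\gamma H^J_{\ell_\gamma},\qquad\|b^J\|_2^2=\sum_\gamma\|b^J_{\ell_\gamma}\|_2^2. \]
By (\ref{eq:count}) we have $\sum_\gamma e^{-3\ell_\gamma/2}\leq C$. So by Lemma~\ref{th:tail} all the operators and functions here are bounded in $L^2$, and deleting the superscript $J$ on either side changes them by at most $Ce^{-\eta J/4}$. Now (\ref{eq:D}), the Lipschitz property of $\det_2$ and Lemma~\ref{th:cyl} give
\[ \Big|D(X)-e^6\prod_\gamma\phi(\ell_\gamma)\Big|\leq Cg^{-\eta/32}. \]
By Lemma~\ref{th:good} and (R2) the theorem holds for any $a<\eta/32$.
\end{proof}

\section{Limit laws}\label{sec:limit}
\begin{proof}[Proof of Theorems~\ref{th:contig} and \ref{th:poisson}]
Let $\Pi$ be the Poisson process of intensity $\nu$. We have $\phi\,d\nu=d\,\Phi(u)$ and $\Phi(-4\pi^2)=-c$, so by Lemma~\ref{th:cyl}
\begin{equation}\label{eq:mass}
\int_0^L\phi\,d\nu=c+\Phi(u(L)).
\end{equation}
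With (\ref{eq:phi}) this shows that $\int|\phi-1|\,d\nu<\infty$. Hence $W=e^6\prod_{\ell\in\Pi}\phi(\ell)$ is almost surely finite and positive, and $\be W=\exp(6+\int(\phi-1)\,d\nu)$. As $L\to\infty$ we have $u(L)-L^2\sim-24L^2e^{-L}$ and $\Phi'(L^2)\sim e^L/4L^2$, so
\[ \int_0^\infty(\phi-1)\,d\nu=c+\lim_{L\to\infty}\big(\Phi(u(L))-\Phi(L^2)\big)=c-6. \]
Thus $\be W=e^c$.

On $A$-good surfaces $\prod_{\ell_\gamma>L}\phi(\ell_\gamma)\to1$ as $L\to\infty$, uniformly in $g$, by (\ref{eq:count}) and (\ref{eq:phi}). So Theorem~\ref{th:density}, Lemma~\ref{th:good} and the theorem of Mirzakhani and Petri show that under $\bp_{WP}$ the pair $(\{\ell_\gamma\},D)$ converges in distribution to $(\Pi,W)$. By Theorem~\ref{th:degree} and (\ref{eq:mean}), $\be_{WP}D\to e^c=\be W$. Non-negative random variables that converge in distribution, and whose means converge to the mean of the limit, are uniformly integrable. So the densities $d\bp_S/d\bp_{WP}=D/\be_{WP}D$ are uniformly integrable, and $\bp_{WP}(A_g)\to0$ implies $\bp_S(A_g)\to0$. The converse follows from $W>0$ and
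\[ \bp_{WP}(A_g)\leq\bp_{WP}(D\leq\epsilon)+\epsilon^{-1}\,\bp_S(A_g)\,\be_{WP}D. \]

Finally let $f\geq0$ be continuous with compact support in $[0,\infty)$. By uniform integrability
\[ \be_S\exp\Big(-\sum_\gamma f(\ell_\gamma)\Big)\longrightarrow e^{6-c}\,\be\prod_{\ell\in\Pi}\phi(\ell)e^{-f(\ell)}=\exp\int(e^{-f}-1)\,\phi\,d\nu. \]
This is the Laplace functional of the Poisson process of intensity $\phi\,d\nu$, whose mean counting function is (\ref{eq:mass}).
\end{proof}

The number $m(JX)$ is the least Dirichlet energy of a map $X\to\br/\bz$ that is not null-homotopic.

\begin{proof}[Proof of Theorem~\ref{th:period}]
By Theorems~\ref{th:contig} and \ref{th:poisson} it is enough to prove the first statement for $\bp_{WP}$. We may assume that $X$ is $A$-good and $\frac14\log g$-cyclic, and that its shortest geodesic is non-separating and of length at most $A$. As in the proof of Theorem~\ref{th:density}, each primitive geodesic of bounded length then has an embedded collar whose width tends to $\infty$ with $g$. In the coordinates of Section~\ref{sec:cyl} this collar is $|\theta|\leq\pi/2-o(1)$. Below, ``bounded'' means bounded independently of $g$.

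Take the map that increases linearly in $\theta$ from $0$ to $1$ across the collar of the shortest geodesic and is constant elsewhere. Its energy shows that $m(JX)\leq\sys(X)/\pi+o(1)$.

Conversely, let $f:X\to\br/\bz$ be a harmonic map of energy $m(JX)$ that is not null-homotopic. Its energy is bounded, so $|df|$ is bounded by the mean value inequality. Apply the spectral gap to $e^{2\pi if}$. After adding a constant to $f$, the integral of ${\rm dist}(f,0)^2$ is bounded. It follows that for each $0<\epsilon\leq\frac14$ the set $S_\epsilon=\{{\rm dist}(f,0)\geq\epsilon\}$ is covered by a bounded number of unit discs.

Choose a regular level set of $f$ inside $S_{1/4}$. Its components have bounded diameter, so each is a product of loops of bounded length based at one of its points. These loops lie in a cyclic group. Thus each component is either null-homotopic, or is homotopic to a primitive geodesic of bounded length and lies within bounded distance of it. The level set is Poincar\'e dual to $[df]\neq0$. So for one such geodesic $\gamma$ the signed number of components homotopic to $\gamma$ is non-zero.

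In the collar of $\gamma$ choose an equidistant curve on each side, beyond all these components and disjoint from $S_\epsilon$. This is possible for large $g$. Every orthogonal segment between the two curves has non-zero intersection number with the level set, so $\int|\partial_\theta f|\,d\theta\geq1-2\epsilon$ along it. As $\theta$ ranges over an interval of length less than $\pi$, the Cauchy-Schwarz inequality gives
\[ m(JX)\geq(1-2\epsilon)^2\ell_\gamma/\pi\geq(1-2\epsilon)^2\sys(X)/\pi.\qedhere \]
\end{proof}

\section{Examples}\label{sec:example}
In genus two there are seven stable graphs, and Lemma~\ref{th:graph} gives
\[ \frac{24^3}{3!}\int_{\mbar_2}\lambda^3=\frac{43}{2160}+\frac1{36}+\frac1{432}-1+\frac1{12}+\frac23+1=\frac45. \]
This recovers the classical value $1/2880$. The table compares Faber's numbers \cite{Fab} with the known Weil-Petersson volumes, using (\ref{eq:mean}).

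\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{||c|c|c||}
\hline\hline
$g$&$\int\lambda^N$&$\be_{WP}D$\\ \hline
2&$1/2880$&$40.19$\\ \hline
3&$1/90720$&$20.04$\\ \hline
4&$1/113400$&$16.18$\\ \hline
5&$31/680400$&$14.64$\\ \hline
$\infty$&&$e^c=11.446\ldots$\\
\hline\hline
\end{tabular}
\end{center}

The two measures are contiguous, but they treat short geodesics differently. The transformation law of $E_2$ gives $u(L)=12L-4\pi^2E_2(e^{-4\pi^2/L})$, and $\Phi'$ has a double zero at $-4\pi^2$. So as $L\to0$ the mean number of points in $[0,L]$ of the limiting process is asymptotic to
\[ \frac{9L^3}{4\pi^4}\quad\text{for }\bp_S,\qquad\qquad\frac{L^2}{4}\quad\text{for }\bp_{WP}. \]
As $L\to\infty$ the Siegel mean falls short of the Weil-Petersson mean by an amount tending to $6-c=3.562\ldots$

\begin{thebibliography}{99}

\bibitem{AMo} N. Anantharaman and L. Monk, \emph{Friedman-Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, arXiv:2502.12268.

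\bibitem{BGr} B. Bakker and S. Grushevsky, \emph{The asymptotic slopes of $\overline{M}_g$ and $\overline{A}_g$}, arXiv:2612.02343.

\bibitem{Bus} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{BSa} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. {\bf 117} (1994), 27--56.

\bibitem{DNo} N. Do and P. Norbury, \emph{Weil-Petersson volumes and cone surfaces}, Geom. Dedicata {\bf 141} (2009), 93--107.

\bibitem{Fab} C. Faber, \emph{Algorithms for computing intersection numbers on moduli spaces of curves, with an application to the class of the locus of Jacobians}, in New trends in algebraic geometry, Cambridge Univ. Press, 1999, 93--109.

\bibitem{GPa} T. Graber and R. Pandharipande, \emph{Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. {\bf 51} (2003), 93--109.

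\bibitem{Gru} S. Grushevsky, \emph{The degree of the Jacobian locus and the Schottky problem}, preprint, 2004.

\bibitem{Hej} D. Hejhal, \emph{The Selberg trace formula for ${\rm PSL}(2,\br)$, Vol.~1}, Lecture Notes in Math. {\bf 548}, Springer, 1976.

\bibitem{Jan} S. Janson, \emph{Random regular graphs: asymptotic distributions and contiguity}, Combin. Probab. Comput. {\bf 4} (1995), 369--405.

\bibitem{Kol} J. Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, in Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. {\bf 10} (1987), 361--398.

\bibitem{MirSim} M. Mirzakhani, \emph{Simple geodesics and Weil-Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. {\bf 167} (2007), 179--222.

\bibitem{MirWei} M. Mirzakhani, \emph{Weil-Petersson volumes and intersection theory on the moduli space of curves}, J. Amer. Math. Soc. {\bf 20} (2007), 1--23.

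\bibitem{MirGro} M. Mirzakhani, \emph{Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. {\bf 94} (2013), 267--300.

\bibitem{MPe} M. Mirzakhani and B. Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. {\bf 94} (2019), 869--889.

\bibitem{MZo} M. Mirzakhani and P. Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. {\bf 25} (2015), 1258--1289.

\bibitem{MTh} L. Monk and J. Thomas, \emph{The tangle-free hypothesis on random hyperbolic surfaces}, Int. Math. Res. Not. (2022), 18154--18185.

\bibitem{Mum} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. {\bf 23} (1977), 39--110.

\bibitem{Sim} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{Wol} S. Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. {\bf 85} (1986), 119--145.

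\bibitem{WXu} Y. Wu and Y. Xue, \emph{Prime geodesic theorem and closed geodesics for large genus}, arXiv:2209.10415.

\bibitem{ZTa} P. Zograf and L. Takhtajan, \emph{A local index theorem for families of $\bar\partial$-operators on Riemann surfaces}, Russian Math. Surveys {\bf 42}:6 (1987), 169--190.

\end{thebibliography}

\end{document}
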